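\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
We show that a generic real algebraic hypersurface of degree at least three in $\bC^{n+1}$ cannot be locally embedded into a sphere of any dimension. For a very general hypersurface of given degree, we find the least dimension of a hyperquadric into which it embeds transversally, and the optimal lower bound for the signature. We also show that a compact, strictly pseudoconvex hypersurface $M$ that is nonsingular in projective space embeds rationally into a sphere if and only if the Segre variety of each $p\in M$ meets $M$ only at $p$.
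\end{abstract}

\title[Embeddings of algebraic hypersurfaces into spheres]{Generic non-embeddability of real algebraic hypersurfaces into spheres, and a criterion for embeddability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A theorem of Webster \cite{W} embeds every Levi nondegenerate, real algebraic hypersurface in $\bC^{n+1}$ transversally into a hyperquadric of some dimension and signature. Forstneri\v c \cite{Fo} and Faran \cite{Fa} showed that most strictly pseudoconvex, real analytic hypersurfaces embed into no sphere, and it was asked whether this can happen for algebraic ones. Ebenfelt and Son \cite{ES} and, independently, Huang and Zaitsev \cite{HZ} showed that it can. Their noncompact examples admit no nonconstant map into any compact, strictly pseudoconvex, real algebraic hypersurface. The compact case, left open in \cite{ES}, was settled by Huang and Xiao \cite{HX}. Building on \cite{HLX}, they proved that certain compact, strictly pseudoconvex hypersurfaces of degree ten in $\bC^2$, perturbations of a Kohn--Nirenberg type hypersurface, embed locally into no sphere. These are all special constructions. In this paper we show that non-embeddability is the rule from degree three on, and we characterize the embeddable hypersurfaces in a natural class.

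The closest earlier result on generic hypersurfaces is due to Kossovskiy and Xiao \cite{KX}. For \emph{fixed} $N$, they show that a Zariski generic hypersurface of degree at least $\mu(n,N)$ has no transversal embedding into a hyperquadric in $\bC^{N+1}$; for instance, one may take $\mu(1,2)=18$. Embeddability is also a question about Hermitian sums of squares, and we shall use work on that subject by Catlin and D'Angelo \cite{CD} and by Putinar and Scheiderer \cite{PS1,PS2}.

Let $n\ge1$, and let $\cP_k$ be the space of real-valued polynomials $\rho(Z,\bar Z)$ of degree at most $k$ on $\bC^{n+1}$. We write $\rho_k$ for the homogeneous part of degree $k$, and $\rho_{i,j}$ for the part of degree $i$ in $Z$ and $j$ in $\bar Z$. \emph{Generic} means outside a proper real algebraic subset. A hypersurface is \emph{defined by} $\rho$ if it is the whole zero set of $\rho$ and $d\rho\ne0$ on it. It is \emph{projectively nonsingular} if it is connected and defined by an irreducible $\rho$, of degree $d$ in $Z$, with $\rho_{d,d}(Z,\bar Z)>0$ for $Z\neq0$. The last condition says that the bihomogenization of $\rho$ has no real zeros at infinity. Such hypersurfaces are compact, and spheres are examples.

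\begin{theorem}\label{generic}
Let $k\ge3$. The following holds for generic $\rho\in\cP_k$. Let $M\subset\{\rho=0\}$ be a strictly pseudoconvex hypersurface, and let $M'\subset\bC^{N+1}$, with $N$ arbitrary, be a compact, strictly pseudoconvex hypersurface defined by a polynomial. Assume that either
\begin{itemize}
\item[(a)] $M'$ is projectively nonsingular (for instance, a sphere), or
\item[(b)] $\rho_k$ takes both signs (as it does when $k$ is odd).
\end{itemize}
Then every local holomorphic map sending a piece of $M$ into $M'$ is constant.
\end{theorem}

The bound $k\ge3$ is sharp. An ellipsoid $\|Z\|^2+\re g(Z)=1$, with $g$ a holomorphic quadratic polynomial, is embedded by $(Z,g(Z))$ into an unbounded model of the sphere. Case (b) gives the conclusion of the main theorem of \cite{ES}, for targets defined by a polynomial, for a generic unbounded zero set. Some restriction on $M'$ is needed in (a), since a compact $M$ embeds into itself.

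Our second result measures how far a typical hypersurface is from being embeddable into a sphere. For $0\le\ell\le N/2$, let
\[
\mathbb H^{N+1}_\ell=\Big\{(z,w)\in\bC^N\times\bC:\ \im w=-\sum_{j\le\ell}|z_j|^2+\sum_{j>\ell}|z_j|^2\Big\}.
\]
Let $\nu_k=\binom{n+1+\lfloor (k-1)/2\rfloor}{n+1}$ be the number of monomials in $Z$ of degree less than $k/2$.

\begin{theorem}\label{signature}
Let $k\ge2$, and let the coefficients of $\rho\in\cP_k$, as a polynomial in $\re Z$ and $\im Z$, be algebraically independent over $\bQ$. Suppose that a local holomorphic map $H$ sends a hypersurface $M\subset\{\rho=0\}$ into $\mathbb H^{N+1}_\ell$, but sends no open subset of $\bC^{n+1}$ into $\mathbb H^{N+1}_\ell$. Then
\[
N\ge\nu_k+\nu_{k+1}-2\qquad\text{and}\qquad \ell\ge\nu_k-1 .
\]
The first bound is attained by a polynomial embedding, transversal wherever $d\rho\ne0$. This embedding also attains the second bound if $k$ is odd, or if $\rho_{k/2,k/2}$ is a sum of Hermitian squares.
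\end{theorem}

The hypothesis holds for almost every $\rho$. For such $\rho$ the theorem gives the exact value of the CR complexity, for which \cite[Problem 3]{KX} asks for a bound. For example, almost every quartic near $\|Z\|^2-1+\eps\|Z\|^4$, with $\eps>0$ small, defines a compact, strictly convex hypersurface whose least signature is exactly $n+1$. More generally, every smooth, compact, strictly pseudoconvex hypersurface is a $C^\infty$ limit of real algebraic ones whose least signatures tend to infinity. To see this, approximate a defining function on a large ball by a polynomial, add $(\|Z\|/R)^k$ with $k$ even and large, and perturb the coefficients.

In both theorems the obstruction lies at infinity. It disappears when $M$ itself is projectively nonsingular, and then we can say exactly when an embedding exists. Let $Q_W=\{Z:\rho(Z,\bar W)=0\}$ be the Segre variety of $W$. An \emph{embedding of $M$ into a sphere} is a holomorphic embedding of a neighborhood of $M$ that sends $M$ into the sphere. \emph{Regular} polynomials are defined in Section \ref{prelim}; a generic polynomial of given degree $d$ in $Z$ is regular.

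\begin{theorem}\label{criterion}
Let $M\subset\bC^{n+1}$ be a projectively nonsingular, strictly pseudoconvex hypersurface, defined by $\rho$ and bounding the domain $D$.
\begin{itemize}
\item[(a)] $M$ has a rational embedding into a sphere if and only if
\begin{equation}\label{S}
Q_p\cap M=\{p\}\quad\text{for every }p\in M.\tag{S}
\end{equation}
\item[(b)] If $\rho$ is regular, then every local holomorphic map sending a piece of $M$ into a sphere is rational. Hence $M$ embeds into a sphere if and only if \eqref{S} holds. If, in addition, $Q_W$ meets $D$ for some $W\in D$, then every such local map is constant.
\end{itemize}
\end{theorem}

The necessity of \eqref{S} in (a) is elementary, and obstructions of this kind appear in \cite{PS1} and \cite{HX}. The new points are its sufficiency and the general rationality statement. D'Angelo asked whether positive polynomials on a strictly pseudoconvex algebraic boundary agree there with sums of Hermitian squares, and a counterexample was given in \cite{PS1}. We obtain a complete answer in our class.

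\begin{corollary}\label{quillen}
Let $M$ and $D$ be as in Theorem \ref{criterion}. Every polynomial that is positive on $M$ agrees on $M$ with a sum of squared moduli of holomorphic polynomials if and only if \eqref{S} holds and $\overline D$ is polynomially convex.
\end{corollary}

The proofs of Theorems \ref{generic} and \ref{signature} have two ingredients. The first is Proposition \ref{structure}, which reduces arbitrary local maps into hyperquadrics to polynomial ones. It extends to all regular $\rho$ the kind of rationality proved by monodromy arguments for the examples of \cite{HLX}; see also the study of branches in \cite{HZ}. The second is an analysis of the leading form $\rho_k$. For Theorem \ref{criterion} we construct a Hermitian form to which the isometric embedding theorem of \cite{CD} applies.

\section{Preliminaries}\label{prelim}

From now on $m=n+1\ge2$. We write $\rho=\sum c_{\alpha\beta}Z^\alpha\bar Z^\beta$, replace $\bar Z$ by an independent variable $\xi$, and put $\cM=\{(Z,\xi):\rho(Z,\xi)=0\}$. If $\rho$ has degree $d$ in $Z$, then $\hat\rho$ is its bihomogenization of bidegree $(d,d)$. We use the notation $\bar h(\xi)=\overline{h(\bar\xi)}$ and $Z\cdot\xi=\sum Z_j\xi_j$. The rank and the eigenvalues of a polynomial in $(Z,\xi)$ are those of its coefficient matrix.

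Let $V$ be a finite-dimensional space of polynomials on $\bC^m$ that contains the affine functions and all the polynomials $\rho(\cdot,\xi)$. A basis of $V$ embeds $\bC^m$ into a projective space. Let $X$ be the closure of the image, and regard the elements of $V$ as linear forms on that space. We call $\rho$ \emph{regular} if, for some $V$ and some $\xi^0\in\bC^m$,
\begin{itemize}
\item[(R1)] the hyperplane $\rho(\cdot,\xi^0)=0$ meets $X$ only at smooth points, and transversally;
\item[(R2)] the forms $\rho_{\xi_j}(\cdot,\xi^0)$, $1\le j\le m$, have no common zero on this hyperplane section $Q$.
\end{itemize}
Both conditions are Zariski open in $\xi^0$. The manifold $Q$ is connected, because $X$ is irreducible of dimension at least two.

\begin{lemma}\label{regular}
Regular polynomials are irreducible. For $k\ge2$, a generic $\rho\in\cP_k$ is regular, and so is every $\rho\in\cP_k$ with algebraically independent coefficients. A generic real polynomial of degree $d\geq1$ in $Z$ is regular.
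\end{lemma}

\begin{proof}
If $\rho$ is regular, then by (R1) the polynomial $\rho(\cdot,\xi)$ is irreducible for generic $\xi$. So if $\rho$ is reducible, it has a nonconstant factor $g(\xi)$. By symmetry $\bar g(Z)$ also divides $\rho$. Then $\rho$ and all $\rho_{\xi_j}$ vanish on $\{\bar g=0\}$, contrary to (R2).

For $\rho\in\cP_k$, let $A$ and $A_j$ be the homogenizations of $\rho(Z,0)$ and $\rho_{\xi_j}(Z,0)$, of degrees $k$ and $k-1$, with homogenizing variable $Z_0$. Assume that $A$ defines a smooth hypersurface in $\bP^m$ and that $A,A_1,\dots,A_m$ have no common zero. This is the nonvanishing of a discriminant and a resultant. These are nonzero polynomials over $\bQ$ in the $c_{\alpha\beta}$, since $A,A_1,\dots,A_m$ involve disjoint sets of coefficients.

Let $V$ be spanned by $\rho(\cdot,0)$ and the polynomials of degree at most $k-1$. It contains every $\rho(\cdot,\xi)$. The variety $X$ lies in the cone over the Veronese variety of degree $k-1$, and the hyperplane $\rho(\cdot,0)=0$ misses the vertex. Away from the vertex the cone is the total space of $\mathcal O_{\bP^m}(k-1)$. If $Y$ is the fiber coordinate, then $X$ is given there by $Z_0Y=A$ and the hyperplane by $Y=0$. Thus (R1) and (R2) hold with $\xi^0=0$ and $Q=\{A=0\}$.

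For the last statement, let $V$ consist of all polynomials of degree at most $d$, so that $X=\bP^m$, and impose the same conditions on the homogenizations of degree $d$.
\end{proof}

\section{Some lemmas and proofs of Theorems \ref{generic} and \ref{signature}}

Let $\rho$ be regular, and let $p$ be a real zero of $\rho$ with $d\rho(p)\ne0$. Since $\rho$ is irreducible, such points are dense in any hypersurface contained in $\{\rho=0\}$. Near $(p,\bar p)$, the set $\cM$ is a manifold and both of its projections to $\bC^m$ are submersions. Let $L$ be the field of meromorphic germs on $\cM$ at $(p,\bar p)$ generated by $Z_1,\dots,Z_m$ and all holomorphic germs in $\xi$. The vector fields
\[
T_{ij}=\rho_{\xi_i}\partial_{\xi_j}-\rho_{\xi_j}\partial_{\xi_i}
\]
preserve $L$ and span the tangent spaces to the fibers of $(Z,\xi)\mapsto Z$ on $\cM$.

\begin{lemma}\label{rational}
If $C\in L$ is annihilated by all $T_{ij}$, then $C$ is a rational function of $Z$.
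\end{lemma}

\begin{proof}
Write $C$ as a quotient of polynomials in $Z$ whose coefficients are holomorphic in $\xi$. Choose $(Z^0,\xi^0)\in\cM$ close to $(p,\bar p)$ such that (R1) and (R2) hold at $\xi^0$. For a small ball $U$ about $\xi^0$, the set
\[
\cM_U=\{(x,\xi)\in X\times U:\rho(x,\xi)=0\}
\]
is a connected manifold by (R1), and $C$ is meromorphic on it. By (R2), the projection $\pi\colon\cM_U\to X$ is a submersion along $Q\times\{\xi^0\}$. By the identity theorem, the derivatives of $C$ along the fibers of $\pi$ vanish. Hence for each $x\in Q$ there is a unique meromorphic germ $c_x$ at $x$ with $C=c_x\circ\pi$ near $(x,\xi^0)$. By uniqueness these germs fit together to a meromorphic function $c$ on a neighborhood of $Q$ in $X$.

It is classical that such a function is rational; here is a proof. Choose a finite linear projection $\phi\colon X\to\bP^m$ for which $Q$ is the preimage of the hyperplane at infinity. Let $g_1,\dots,g_s$ be a basis of $\bC(X)$ over $\bC(\bP^m)$. The traces $\operatorname{Tr}_\phi(cg_i)$ are meromorphic outside a ball in $\bC^m\subset\bP^m$. They extend to $\bP^m$ by the Hartogs--Levi theorem, so they are rational. Since the trace form is nondegenerate, some $c'\in\bC(X)$ has the same traces. The matrix of values of the $g_i$ on a generic fiber of $\phi$ is invertible, so $c=c'$.
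\end{proof}

\begin{proposition}\label{structure}
Let $\langle\cdot,\cdot\rangle$ be a Hermitian form on $\bC^s$. Let $F$ be a germ at $p$ of a holomorphic map to $\bC^s$ with $\langle F,F\rangle=0$ on $\{\rho=0\}$. Then
\[
F=\sum_a h_aP_a\qquad\text{(a finite sum)},
\]
where the $h_a$ lie in the span over $\bC(Z)$ of the components of $F$, the $P_a$ are polynomial maps, and $\rho(Z,\bar W)$ divides every $\langle P_a(Z),P_b(W)\rangle$.
\end{proposition}

\begin{proof}
We first claim that meromorphic germs $h_a(Z)$ that are linearly independent over $\bC(Z)$ remain independent over $L$. Otherwise, take a shortest relation $\sum C_ah_a=0$ with $C_a\in L$ and one coefficient equal to $1$. Applying $T_{ij}$ gives a shorter relation, so $T_{ij}C_a=0$. By Lemma \ref{rational} all $C_a$ lie in $\bC(Z)$, a contradiction. By symmetry, the claim also holds with $Z$ and $\xi$ interchanged.

Now let the $h_a$ be a basis over $\bC(Z)$ of the span of the components of $F$. After dividing them by a polynomial, we have $F=\sum h_aP_a$ with $P_a$ polynomial. Put $g_{ab}(Z,\bar W)=\langle P_a(Z),P_b(W)\rangle$. Complexifying the hypothesis gives
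\[
\sum_a h_a(Z)\sum_b\bar h_b(\xi)g_{ab}(Z,\xi)=0\quad\text{on $\cM$ near }(p,\bar p).
\]
The inner sums lie in $L$, so they vanish by the claim. The symmetric claim then gives $g_{ab}=0$ on $\cM$ near $(p,\bar p)$. As $\rho$ is irreducible, it divides $g_{ab}$.
\end{proof}

\begin{corollary}\label{sphere}
If $\rho$ is regular, every local holomorphic map $H$ sending a piece of the hypersurface $\{\rho=0\}$ into a sphere is rational.
\end{corollary}

\begin{proof}
Apply the proposition to $F=(1,H)$ and the form with one negative eigenvalue that defines the sphere. At real zeros $Z$ of $\rho$, the vectors $P_a(Z)$ span an isotropic subspace, so they are proportional. A real hypersurface is a uniqueness set, so they are proportional for all $Z$. Thus $(1,H)$ is a scalar multiple of a polynomial map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
We first specify the generic set. Among complex polynomials of degree at most $k$ in $\lambda$, those that fail to have $k$ nonzero roots of distinct moduli form a semialgebraic set with empty interior. So a nonzero real polynomial $\Theta$ in the coefficients vanishes on this set. We require that $\rho$ be regular and that $\Theta(\rho_k(\lambda x,\bar y))$ not vanish identically in $(x,y)\in\bC^m\times\bC^m$. This holds for generic $\rho$: when $x,y$ are the first two coordinate vectors, $\rho_k(\lambda x,\bar y)$ is an arbitrary complex polynomial of degree at most $k$. For such $\rho$, and all $(x,y)$ in a dense open set,
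\begin{equation}\label{roots}
\lambda\mapsto\rho_k(\lambda x,\bar y)\ \text{ has $k$ nonzero roots of distinct moduli.}
\end{equation}

Let $\rho'$ define $M'$, and suppose that $H$ is nonconstant. A local holomorphic map between strictly pseudoconvex, real algebraic hypersurfaces is algebraic \cite{H,Z}, so $H$ is algebraic. Apply Proposition \ref{structure} to the vector of monomials in $H$ and the Hermitian form given by the coefficients of $\rho'$. We obtain
\[
\rho'(H(Z),\bar H(\xi))=\rho(Z,\xi)\sum_{a,b}h_a(Z)\bar h_b(\xi)u_{ab}(Z,\xi),
\]
with $u_{ab}$ polynomial and $h_a$ algebraic. This identity can be continued in $Z$ and in $\xi$ independently. Hence there is a proper algebraic subset $\Sigma\subset\bC^m$, containing the poles and branch points, such that for \emph{any} two branches $H_1,H_2$ of $H$,
\begin{equation}\label{branches}
\rho'\big(H_1(Z),\overline{H_2(W)}\big)=0\quad\text{if }\rho(Z,\bar W)=0\text{ and }Z,W\notin\Sigma .
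\end{equation}

Next we expand $H$ at a generic point at infinity. Any nonempty open subset of $\bC^m$ contains a ball $U$ with the following property. There are an integer $e\geq1$, a disc $\Delta$ about $0$, and a holomorphic map $G\colon U\times\Delta\to\bP^{N+1}$ such that, for $\tau\ne0$, we have $x/\tau^e\notin\Sigma$ and $G(x,\tau)$ is a branch of $H$ at $x/\tau^e$. Indeed, for directions $x$ away from the closure of $\Sigma$, the monodromy in $\tau$ is trivial for suitable $e$. One then divides the homogeneous coordinates by a power of $\tau$ and shrinks $U$ to avoid indeterminacy.

Let $x,y\in U$ satisfy \eqref{roots}, let $\lambda$ be one of the roots, and let $\mu_0^e=\lambda$. We have
\[
(\mu\tau)^{ek}\rho\big(x/\tau^e,\bar y/(\mu\tau)^e\big)=\rho_k(\mu^ex,\bar y)+O(\tau).
\]
Since the root is simple, the left side vanishes along a holomorphic curve $\mu=\mu(\tau)$ with $\mu(0)=\mu_0$. By \eqref{branches},
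\begin{equation}\label{curve}
\hat\rho'\big(G(x,\tau),\bar G(\bar y,\mu(\tau)\tau)\big)=0 .
\end{equation}

We claim that, for suitable $U$, we have $G(x,0)\in M'$ for all $x\in U$. In case (a), put $\tau=0$ in \eqref{curve}. By density the resulting identity holds for all $x,y\in U$. Taking $y=x$ shows that $G(x,0)$ is a real zero of $\hat\rho'$, hence a point of $M'$.

In case (b), $\rho_k$ takes both signs on some circle $\{e^{i\theta}x\}$. Otherwise, the mean of $\rho_k$ over this circle would be nonzero, and would give the sign of $\rho_k$ there, for all $x$ in the connected dense set $\{\rho_{k,0}\ne0\}$. Then $\rho_k$ would be semidefinite. Choose $U$ to consist of points $x$ with such a sign change. For each $x\in U$ there are $\tau_j\to0$ such that $x/\tau_j^e$ is a real zero of $\rho$. By \eqref{branches}, $G(x,\tau_j)\in M'$, and the claim follows from the compactness of $M'$.

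Since $M'$ contains no complex curves, $G(\cdot,0)$ is a constant $p'\in M'$. Choose coordinates $(z,w)$ centered at $p'$ in which $\rho'$ is a unit times
\[
w+\bar w-z\cdot\bar z+(\text{terms of weight}\ge3),
\]
where $z$ has weight $1$ and $w$ has weight $2$. Write $G=(f,g)$ with $f=\sum f_j(x)\tau^j$ and $g=\sum g_j(x)\tau^j$. Put $b=\min(\ord_\tau f,\frac12\ord_\tau g)$. Then $0<b<\infty$, since $H$ is nonconstant. The coefficient of $\tau^{2b}$ in \eqref{curve} gives
\begin{equation}\label{trinomial}
g_{2b}(x)-\mu_0^{b}\,f_b(x)\cdot\overline{f_b(y)}+\mu_0^{2b}\,\overline{g_{2b}(y)}=0,
\end{equation}
where the middle term is absent if $b$ is not an integer. By the choice of $b$, the three coefficients do not all vanish identically in $(x,y)$. Choose $(x,y)$ satisfying \eqref{roots} at which one of them is nonzero. Then \eqref{trinomial} allows at most two values of $|\mu_0|$, whereas \eqref{roots} provides $k\ge3$ values. This contradiction proves the theorem.
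\end{proof}

For Theorem \ref{signature} we need two lemmas on ranks. The first is a version of a result of D'Angelo and Lebl \cite{DL}; see also \cite{AL}.

\begin{lemma}\label{power}
Every nonzero multiple of $(Z\cdot\xi)^i$ in $\bC[Z,\xi]$ has rank at least $\binom{m-1+i}{i}$.
\end{lemma}

\begin{proof}
Increasing $i$, we may write the multiple as $K=v\,(Z\cdot\xi)^i$, where $v$ is not divisible by the irreducible polynomial $Z\cdot\xi$. Then $v(Z^0,\xi^0)\ne0$ for some nonzero $Z^0,\xi^0$ with $Z^0\cdot\xi^0=0$. After dual linear changes of $Z$ and $\xi$, we may assume that $Z^0=(1,0,\dots,0)$ and $\xi^0=(0,\dots,0,1)$. Substitute $Z=(1,\eps z,\eps^2w)$ and $\xi=(\eps^2\omega,\eps\zeta,1)$. As $\eps\to0$, the polynomial $\eps^{-2i}K$ tends to $v(Z^0,\xi^0)(\omega+z\cdot\zeta+w)^i$, which has rank $\binom{m-1+i}{i}$. Neither the substitution nor the limit can increase the rank.
\end{proof}

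For $0\le j\le k$, put $i(j)=\min(j,k-j)$ and $r_j=\binom{m-1+i(j)}{i(j)}$. Then
\begin{equation}\label{sums}
\sum_{j>k/2}r_j=\sum_{j<k/2}r_j=\nu_k,\qquad\sum_{j=0}^kr_j=\nu_k+\nu_{k+1}.
\end{equation}

\begin{lemma}\label{newton}
Let $f(Z,\xi)$ be homogeneous of degree $k$, with coefficients algebraically independent over $\bQ$. Let $K=uf\ne0$ be homogeneous of degree $s$. Then there are integers $w_0<w_1<\dots<w_k$ with $\rank K_{w_j,s-w_j}\ge r_j$ for all $j$.
\end{lemma}

\begin{proof}
Fix $s$. The pairs $(f,[u])$ for which the conclusion fails form a Zariski closed set defined over $\bQ$. Since $[u]$ ranges over a projective space, the projection of this set to the space of all $f$ is also closed and defined over $\bQ$. It suffices to find one point outside this projection, over any extension field of $\bQ$. We use the field of complex Puiseux series in $\tau$, and take
\[
f=\sum_{j=0}^k\tau^{j^2}f_j,\qquad f_j=(Z\cdot\xi)^{i(j)}Z_1^{j-i(j)}\xi_1^{k-j-i(j)} .
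\]
Let $u=\sum u_e\ne0$ be homogeneous, where $u_e$ has degree $e$ in $Z$. The order of a polynomial is the least order in $\tau$ of its coefficients, and its initial form is the coefficient of that power of $\tau$.

For $\sigma\in(2j-1,2j+1)$, the function $l\mapsto l^2-\sigma l$ has its unique minimum over the integers at $l=j$. Choose $\sigma_j$ in this interval so that $e\mapsto\ord u_e-\sigma_je$ also has a unique minimum, at $e_j$. Since $\sigma_j$ increases with $j$, the sequence $e_j$ is nondecreasing. So $w_j=e_j+j$ is strictly increasing. In
\[
K_{w_j,s-w_j}=\sum_{e+l=w_j}\tau^{l^2}u_ef_l,
\]
the term $(e,l)=(e_j,j)$ has smaller order than all the others. Hence the initial form of this sum is a nonzero multiple of $f_j$. By Lemma \ref{power} the initial form has rank at least $r_j$, and therefore so does the sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{signature}]
The hyperquadric is given by a Hermitian form on $\bC^{N+2}$ with $\ell+1$ negative eigenvalues. By Lemma \ref{regular}, Proposition \ref{structure} applies to $F=(1,H)$. Since $\langle F,F\rangle\not\equiv0$, some $\langle P_a,P_b\rangle$ is not identically zero. By polarization, some constant linear combination $P$ of the $P_a$ has $K=\langle P,P\rangle\not\equiv0$. The polynomial $K$ is divisible by $\rho$, has rank at most $N+2$, and has at most $\ell+1$ negative eigenvalues.

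Let $s=\deg K$. The leading form $K_s$ is the limit of $t^{-s}K(tZ,t\bar Z)$ as $t\to+\infty$, so it obeys the same two bounds. It is a multiple of $\rho_k$, whose coefficients $c_{\alpha\beta}$ are algebraically independent. Let the $w_j$ be given by Lemma \ref{newton}. The blocks $K_{w,s-w}$ occupy disjoint rows and columns of the matrix of $K_s$. Hence $N+2\ge\sum r_j=\nu_k+\nu_{k+1}$.

For $w\ne s/2$, the blocks $K_{w,s-w}$ and $K_{s-w,w}$ together form a direct summand $\left(\begin{smallmatrix}0&B\\B^*&0\end{smallmatrix}\right)$, which has $\rank B$ negative eigenvalues. Therefore
\[
\ell+1\ge\sum_{w>s/2}\rank K_{w,s-w}=\sum_{w<s/2}\rank K_{w,s-w}.
\]
Since the $w_j$ increase, either $w_j>s/2$ for all $j>k/2$, or $w_j<s/2$ for all $j<k/2$. In both cases \eqref{sums} gives $\ell+1\ge\nu_k$.

For sharpness we use Webster's construction. Write
\[
\rho=2\re\sum_{|\beta|<k/2}g_\beta(Z)\bar Z^\beta+\rho_{k/2,k/2},
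\]
where the last term is absent for odd $k$ and is a nondegenerate form for even $k$. Take as homogeneous coordinates the $Z^\beta$ and $g_\beta$ with $|\beta|<k/2$, together with the monomials of degree $k/2$. These $\nu_k+\nu_{k+1}$ polynomials include $1,Z_1,\dots,Z_m$, so they embed $\bC^m$. They pull a nondegenerate Hermitian form back to $\rho$. This form has exactly $\nu_k$ negative eigenvalues if the last term is absent or is a sum of Hermitian squares.
\end{proof}

\section{Proof of Theorem \ref{criterion}; a construction}

A \emph{kernel} is a function $K(x,\bar y)$, holomorphic in $(x,\bar y)$, with $K(y,\bar x)=\overline{K(x,\bar y)}$. We write $K(x)=K(x,\bar x)$. A \emph{form} in this section is a real bihomogeneous polynomial on $\bC^{m+1}$, regarded in local trivializations as a kernel on $\bP^m$. We call $K$ \emph{strong} on a compact set $S$ if $K(x)>0$ and $\log K(x)$ is strictly plurisubharmonic at every point of $S$, and
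\[
|K(x,\bar y)|^2<K(x)K(y)\quad\text{for distinct }x,y\in S .
\]
This is the strong global Cauchy--Schwarz condition of Catlin and D'Angelo. We use the following case of their theorem.

\begin{theorem}[\cite{CD}; see also {\cite[Theorem 2]{TT}}]\label{CD}
If a form $K$ is strong on $\bP^m$, then for all large $s$ we have $K^s=\|P\|^2$, where the components of $P$ are a basis of the homogeneous holomorphic polynomials of the appropriate degree.
\end{theorem}

For any kernel $\varphi$, Taylor's formula gives
\begin{equation}\label{taylor}
\varphi(x)+\varphi(y)-2\re\varphi(x,\bar y)=\sum\varphi_{i\bar j}(x)(y_i-x_i)\overline{(y_j-x_j)}+O(|x-y|^3).
\end{equation}
Applying this to $\log K$ near the diagonal, and using compactness away from it, we obtain two facts.
\begin{itemize}
\item[(K1)] A kernel that is strong on $S$ is strong on a compact neighborhood of $S$. Every kernel that is uniformly close enough to it on a fixed neighborhood of $S\times S$ is strong on $S$.
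\item[(K2)] If $E$ is strong on $S$ and $K(x)>0$ on $S$, then $KE^i$ is strong on $S$ for all large $i$.
\end{itemize}
Sums and products of strong kernels are strong. Strongness is also preserved on adding a Hermitian square $h\bar h$, and on multiplying by $h\bar h$ when $h$ has no zeros.

In the next two lemmas, $M$, $\rho$ and $D=\{\rho<0\}$ are as in Theorem \ref{criterion}, $d$ is the degree of $\rho$ in $Z$, and \eqref{S} is assumed. We use repeatedly that an irreducible affine hypersurface is unbounded, and remains connected when a proper subvariety is removed.

\begin{lemma}\label{convex}
For $x,y\in\overline D$, we have $\rho(x,\bar y)=0$ only if $x=y\in M$. Moreover, there is a homogeneous holomorphic polynomial $q$ of degree $d$ such that $\overline D$ lies in the affine variety $Y=\bP^m\setminus\{q=0\}$ and is convex with respect to the regular functions on $Y$.
\end{lemma}

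\begin{proof}
Let $p\in M$. If a component of $Q_p$ met $D$, then it would meet $M$ at a point other than $p$, by the remark above. So $Q_p\cap\overline D=\{p\}$. By symmetry, $Q_W\cap M=\emptyset$ for $W\in D$, and hence $Q_W\cap\overline D=\emptyset$. This is the first statement.

Fix $W^0\in D$ and put $q=\hat\rho(\cdot,\bar W^0)$. Let $\Lambda$ be the hull of $\overline D$ in $Y$. For $W\in D$, the function $q_W=\hat\rho(\cdot,\bar W)/q$ is regular on $Y$ and has no zeros on $\overline D$. If it has no zeros on $\Lambda$, then the Oka--Weil theorem applied to $1/q_W$ gives $\min_\Lambda|q_W|=\min_{\overline D}|q_W|$. So the set of $W\in D$ for which $q_W$ has no zeros on $\Lambda$ is open and closed. It contains $W^0$, so it is all of $D$.

Every point outside $\overline D$ and close to $M$ lies on some $Q_W$ with $W\in D$: take for $W$ its Schwarz reflection in a complex line normal to $M$. Thus $\overline D$ is open and closed in $\Lambda$. The Oka--Weil theorem, applied to the function equal to $0$ near $\overline D$ and to $1$ near $\Lambda\setminus\overline D$, gives $\Lambda=\overline D$.
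\end{proof}

\begin{lemma}\label{inside}
There is a kernel $u$ near $\overline D\times\overline D$ such that $1+\rho u$ is strong on $\overline D$.
\end{lemma}

\begin{proof}
Put $r=-\rho$ and $K_0=\eps(1+x\cdot\bar y)$, with $\eps>0$ so small that $|K_0|\le1/2$ on $\overline D\times\overline D$. For large $t$, put
\[
G=\frac{1-K_0}{1+tr},\qquad K=K_0+G=1+\rho\,\frac{t(1-K_0)}{1+tr}.
\]
We show that $K$ is well defined and strong on $\overline D$.

Choose $\lambda>0$ so that $-\tilde r$ is strictly plurisubharmonic near $M$, where $\tilde r=r/(1+\lambda r)$. Let
\[
\mathcal N=\{(x,y)\in\overline D\times\overline D:\ |x-y|<\delta,\ \dist(x,M)<\delta\}.
\]
Below, $c$ and $C$ are positive constants independent of $t$ and of the small number $\delta$. By \eqref{taylor},
\begin{equation}\label{peak}
\re\tilde r(x,\bar y)\ge\tfrac12\big(\tilde r(x)+\tilde r(y)\big)+c|x-y|^2\quad\text{on }\mathcal N .
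\end{equation}
Let $\eta=1/(t-\lambda)\in(0,\delta]$ and $v=(1-K_0)/(1+\lambda r)$, so that $G=\eta v/(\eta+\tilde r)$. On $\mathcal N$, the numbers $a=\eta+\tilde r(x)$ and $b=\eta+\tilde r(y)$ lie in $(0,C\delta]$. By \eqref{peak}, and by \eqref{taylor} applied to $\log v$,
\begin{align*}
|\eta+\tilde r(x,\bar y)|&\ge\sqrt{ab}\,\Big(1+\frac{c|x-y|^2}{C\delta}\Big),\\
|v(x,\bar y)|&\le\sqrt{v(x)v(y)}\,\big(1+C|x-y|^2\big).
\end{align*}
Fix $\delta\le c/C^2$. Then, for all large $t$, the kernel $G$ is finite on $\mathcal N$ and satisfies $|G(x,\bar y)|^2\le G(x)G(y)$ there. Also $G(x)>0$ on $\overline D$. Adding a positive semidefinite $2\times2$ matrix to another does not decrease its determinant. Hence on $\mathcal N$,
\[
K(x)K(y)-|K(x,\bar y)|^2\ge K_0(x)K_0(y)-|K_0(x,\bar y)|^2\ge\eps^2|x-y|^2 .
\]
By \eqref{taylor} and continuity, $\log K$ is strictly plurisubharmonic at all $x\in\overline D$ with $\dist(x,M)<\delta$.

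By Lemma \ref{convex}, $r$ has no zeros on the compact set $(\overline D\times\overline D)\setminus\mathcal N$, so $G=O(1/t)$ there. For pairs in this set with $|x-y|\ge\delta/2$, and for large $t$, we get
\[
|K(x,\bar y)|^2<K_0(x)K_0(y)\le K(x)K(y).
\]
The remaining pairs lie in $S\times S$, where $S=\{x\in D:\dist(x,M)\ge\delta/2\}$. Since $G\to0$ uniformly near $S\times S$, the kernel $K$ is strong on $S$ for large $t$, by (K1).
\end{proof}

The next lemma lets us pass from $\overline D$ to all of $\bP^m$.

\begin{lemma}\label{glue}
Let $B=h\bar h$ and $E$ be forms of equal bidegree, with $h$ holomorphic and $E$ strong on $\bP^m$. Let $\Phi$ and $\Psi$ be forms of equal bidegree, with $\Phi$ strong on $\{E\le B\}$ and $\Psi$ strong on $\{E\ge B\}$. Then $K_j=\Phi B^j+\Psi E^j$ is strong on $\bP^m$ for all large $j$.
\end{lemma}

\begin{proof}
By (K1), there is $t\in(0,1)$ such that $\Phi$ is strong on $S_1=\{tE\le B\}$ and $\Psi$ is strong on $S_2=\{tB\le E\}$.

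Every point has a compact neighborhood on which $K_j$ is strong for all large $j$. Near a point where $E=B$, both summands are strong. Near a point where $E<B$, write $K_j=B^j(\Phi+\Psi(E/B)^j)$ and use (K1). Near a point where $E>B$, write $K_j=E^j(\Psi+\Phi(B/E)^j)$ and argue in the same way. By compactness, it remains to prove the strict inequality for pairs with $\dist(x,y)\ge\delta$, for a fixed $\delta>0$.

Normalize homogeneous coordinates by $\max(B(x),E(x))=1$. Off $S_1$ we have $B<t$ and $E=1$. Off $S_2$ we have $E<t$ and $B=1$. It follows that, uniformly in $x$ as $j\to\infty$,
\[
K_j(x)\ge c>0\qquad\text{and}\qquad\Phi(x)B(x)^j\le K_j(x)+o(1).
\]
Let $\dist(x,y)\ge\delta$. Then $|E(x,\bar y)|$ is bounded away from $1$, so $(\Psi E^j)(x,\bar y)=o(1)$. If $x$ or $y$ lies outside $S_1$, then $|B(x,\bar y)|\le\sqrt t$, so $(\Phi B^j)(x,\bar y)=o(1)$ as well. If both lie in $S_1$, then $|\Phi(x,\bar y)|\le\kappa\sqrt{\Phi(x)\Phi(y)}$ with a fixed $\kappa<1$. In all cases,
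\[
|K_j(x,\bar y)|\le\kappa\sqrt{K_j(x)K_j(y)}+o(1),
\]
which gives the strict inequality for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
(a) Let $H=P/q$, in lowest terms, be a rational embedding of $M$ into the unit sphere. Then $q\ne0$ on $M$, and the irreducible polynomial $\rho$ divides $|q|^2-\|P\|^2$. If $p,p'\in M$ and $\rho(p',\bar p)=0$, it follows that $H(p')\cdot\overline{H(p)}=1$. Hence $H(p')=H(p)$, and $p'=p$.

Conversely, assume \eqref{S}, and let $q$ and $Y$ be as in Lemma \ref{convex}. Let $u$ be given by Lemma \ref{inside}. By the Oka--Weil theorem, $uq\bar q$ is a uniform limit near $\overline D\times\overline D$ of kernels that are regular on $Y\times\overline Y$. By (K1), one such kernel $u_1$ makes
\[
K_1=1+\frac{\hat\rho}{q\bar q}\,u_1
\]
strong on a compact neighborhood $S\subset Y$ of $\overline D$.

Let $x\in\bP^m\setminus\operatorname{int}S$. There is a homogeneous polynomial $f$, of some degree $de$, with $|f|<|q|^e$ on $\overline D$ and $|f(x)|>|q(x)|^e$. This follows from convexity if $x\in Y$, and is trivial if $q(x)=0$. By compactness, finitely many such $f$ serve for all $x$. Raise them to high powers of a common degree, again written $de$, and call the results $f_1,\dots,f_l$. With $B=(q\bar q)^e$, and with $\eps>0$ small, the form
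\[
E=\sum|f_i|^2+\eps\,\big(|Z_0|^2+\|Z\|^2\big)^{de}
\]
is strong on $\bP^m$ and satisfies $\overline D\subset\{E<B\}$ and $\{E\le B\}\subset S$.

For large $i$, the expression $\Phi=(q\bar q)^{ei+1}K_1$ is a form, and it is strong on $\{E\le B\}$. Since $M$ is projectively nonsingular, $\hat\rho>0$ on $\bP^m\setminus\overline D$. So by (K2), the form $\Psi=\hat\rho E^i$ is strong on $\{E\ge B\}$ for large $i$. It has the same bidegree as $\Phi$. Lemma \ref{glue} now gives a form $\Phi B^j+\Psi E^j$ that is strong on $\bP^m$ and congruent to a power of $q\bar q$ modulo $\hat\rho$. By Theorem \ref{CD}, for some $s$,
\begin{equation}\label{final}
\|P\|^2\equiv|q|^{2s}\pmod{\hat\rho},
\end{equation}
where $P$ is a basis of the homogeneous polynomials of degree $ds$. The map $P/q^s$ embeds $Y$ and sends $M$ into the unit sphere.

(b) Rationality is Corollary \ref{sphere}, and the equivalence then follows from (a). For the last assertion, let $H=P/q$, in lowest terms, be a nonconstant map sending a piece of $M$ into the unit sphere. As above, $\rho$ divides $|q|^2-\|P\|^2$. If a component of $\{q=0\}$ met $D$, then it would meet $M$ at a point where $P\ne0$, which is impossible. So $H$ is holomorphic in $D$.

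Every point of $D$ lies on a complex line that avoids the set $\{P=0,\ q=0\}$, since this set has codimension at least two. On such a line, $q$ has no zeros in $\overline D$, and the maximum principle gives $\|H\|\le1$. As $H$ is nonconstant, $\|H\|<1$ in $D$. If $Z,W\in D$ and $Z\in Q_W$, then $H(Z)\cdot\overline{H(W)}=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{quillen}]
If $\overline D$ is polynomially convex and \eqref{S} holds, we may take $q=Z_0^d$ in the construction. Since $P$ is a basis, \eqref{final} shows that $1-\eps\|Z\|^2$ is a sum of Hermitian squares modulo $\rho$ for small $\eps>0$. By \cite[Proposition 3.2]{PS2}, if this holds for one $\eps>0$, then every polynomial positive on $M$ is such a sum modulo $\rho$.

Conversely, suppose that $C-\|Z\|^2=\|P\|^2$ on $M$ for some $C>0$ and some polynomial map $P$. Then $H=(Z,P)/\sqrt C$ embeds $M$ into the sphere, so \eqref{S} holds. The polynomial hull of $\overline D$ lies in $\{\|H\|\le1\}$. By Hopf's lemma, $\|H\|>1$ just outside $M$. So $\overline D$ is open and closed in its hull, and equals it, as in Lemma \ref{convex}.
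\end{proof}

\section{Concluding remarks}

Theorem \ref{criterion} also decides \emph{local} embeddability outside a nowhere dense set of polynomials of degree $d$ in $Z$. Condition \eqref{S} is open, because \eqref{peak} holds with locally uniform constants. Having a zero in $D\times D$ is open by Hurwitz's theorem. If \eqref{S} fails at a pair $a\ne b$, choose affine functions $f,g$ with $f(a)=g(b)=1$ and $f(b)=g(a)=0$. Then $\rho-\eps(|f|^2+|g|^2)$ has the zero $(a,\bar b)$, and $a,b$ lie in its domain. So, off a nowhere dense set, either $M$ embeds globally into a sphere or all local maps are constant.

The transition can be seen in the compact, strictly convex quartics
\[
M_\delta:\quad\|Z\|^4+\sum_{j=1}^m|Z_j|^4=1+\delta\|Z\|^2,\qquad|\delta|\text{ small}.
\]
They are regular. Indeed, take $X=\bP^m$ and $\xi^0=(1,\dots,1)$. Then $Q$ is the quadric $R=0$, where
\[
R=\Big(\sum_{j\ge1}Z_j\Big)^2+\sum_{j\ge1}Z_j^2-\delta Z_0\sum_{j\ge1}Z_j-Z_0^2,
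\]
and the forms in (R2) are $Z_j\,\partial R/\partial Z_j$. Conditions (R1) and (R2) hold because all principal minors of $R$ are nonzero. For $\delta<0$, a monomial map embeds $M_\delta$ into a sphere. For $\delta=0$, the quadratic monomials give an immersion, but there is no embedding, since $-p\in Q_p$. For $\delta>0$, the equation $2t^2=1+\delta t$ has roots $t_-<0<t_+$ with $|t_-|<t_+$. The point $W=(\sqrt{|t_-|},0,\dots,0)$ then satisfies $\pm W\in D$ and $-W\in Q_W$. So every local map of $M_\delta$ into a sphere is constant.

Neither hypothesis in Theorem \ref{criterion}(b) can be dropped. First, for small $\eps>0$, a generic quartic close to $\|Z\|^2-1+\eps\|Z\|^4$ is regular and defines a compact, strictly convex hypersurface. It satisfies \eqref{S}, being close to the sphere, but by Theorem \ref{generic} it is not embeddable. So projective nonsingularity is needed.

Second, put $q_\pm(Z)=1\pm\sqrt{1-\eps Z\cdot Z}$, and let $\rho$ be the product of the four expressions $1+Z\cdot\xi-q_\pm(Z)q_\pm(\xi)$. For $\eps=0$ this polynomial is $(Z\cdot\xi-3)(1+Z\cdot\xi)^3$. So for small $\eps>0$ it defines a strictly convex hypersurface $M$, has $\rho_{4,4}>0$, and has zeros in $D\times D$. Its zero set is the image of the hypersurface $1+Z\cdot\xi=qq'$ in the product of two copies of the quadric $q^2-2q+\eps Z\cdot Z=0$. That hypersurface is irreducible, because its fiber over $(\xi,q')=(0,2)$ is a smooth quadric. Hence $\rho$ is irreducible and $M$ is projectively nonsingular. By Lemma \ref{convex}, \eqref{S} fails. Yet $(1,Z)/q_+(Z)$ embeds $M$ into a sphere, so regularity is needed too.

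Thus \eqref{S} is not a criterion for all compact, strictly pseudoconvex, real algebraic hypersurfaces, and we do not have one that covers the degenerate cases. Theorem \ref{signature} also leaves one case open. For even $k$, its bound on the signature is attained on an open set, but we have not found the exact value when $\rho_{k/2,k/2}$ is indefinite.

\begin{question}
Let $k$ be even, let $\rho\in\cP_k$ have algebraically independent coefficients, and let $\rho_{k/2,k/2}$ have $a$ positive and $b$ negative eigenvalues. Is the least signature in Theorem \ref{signature} equal to that of Webster's embedding, namely $\nu_k-1+\min(a,b)$?
\end{question}

\end{document}
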